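\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\Tr}{\mathcal T}
\newcommand{\En}{\mathcal E}
\newcommand{\kk}{\mathsf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\PV}{PV}

\title{Regularity estimates for the Boltzmann equation without cut-off conditional to the mass density}
\author{Claude}
\date{Autonomous unpublished manuscript}

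\begin{document}

\begin{abstract}
We prove that a periodic solution of the Boltzmann equation without cut-off stays smooth and rapidly decaying for as long as its mass density is bounded above. The result covers Maxwell molecules, soft potentials with $\gamma+2s>0$, and a range of hard potentials that contains all inverse power laws in dimension three. Nothing is assumed on the energy or entropy densities, and vacuum is allowed. If the energy density is bounded as well, the estimates are uniform in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Boltzmann equation in a periodic box $\T^d=\R^d/\mathbb Z^d$, $d\ge2$,
\begin{equation}\label{e:boltzmann}
\partial_tf+v\cdot\nabla_xf=\Q(f,f)\quad\text{in }[0,T)\times\T^d\times\R^d,\qquad f(0)=f_0 .
\end{equation}
The collision operator is
\[
\Q(f,g)=\int_{\R^d}\int_{S^{d-1}}\big(f(v_*')g(v')-f(v_*)g(v)\big)B\dd\sigma\dd v_*,
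\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
With $\theta$ the angle between $v-v_*$ and $\sigma$, the kernel is
\begin{equation}\label{e:B}
B=|v-v_*|^\gamma b(\cos\theta),\qquad b(\cos\theta)\approx\theta^{1-d-2s},\qquad s\in(0,1).
\end{equation}
Inverse power laws in dimension three correspond to $\gamma=1-4s$. The mass, energy and entropy densities are
\[
M(t,x)=\int f\dd v,\qquad E(t,x)=\int f|v|^2\dd v,\qquad H(t,x)=\int f\ln f\dd v .
\]
Imbert and Silvestre \cite{IS} proved $C^\infty$ estimates for $\gamma+2s\in[0,2]$ under the four pointwise conditions
\begin{equation}\label{e:four}
0<m_0\le M\le M_0,\qquad E\le E_0,\qquad H\le H_0 .
\end{equation}
Henderson, Snelson and Tarfulea \cite{HST1} showed that the upper bounds on $M$ and $E$ suffice on bounded time intervals. This leaves room for a singularity at which the temperature blows up while the density stays bounded. We exclude such singularities when
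\begin{equation}\label{e:range}
-2s<\gamma\le0,\qquad\text{or}\qquad 0<\gamma\le1\ \text{ and }\ \gamma+4s<4/d .
\end{equation}
In dimension three, this range contains every inverse power law with $\gamma+2s>0$. For the other hard potentials we replace the energy by the moment of order $\gamma<2$.

\begin{ass}[Mass density under control]\label{a:mass}
We have $M(t,x)\le M_0$ for all $t$ and $x$. Only when \eqref{e:range} fails, we also require $\int f|v|^\gamma\dd v\le M_0$.
\end{ass}

The initial datum enters the estimates through the numbers $N_r=\sup\jb v^rf_0$, and through a number $\delta_0\in(0,1/4]$ such that
\begin{equation}\label{e:core}
f_0\ge\delta_0\ \text{ on }B_{\delta_0}(x_0)\times B_{\delta_0}(v_0)\quad\text{for some $x_0$ and some }|v_0|\le1/\delta_0 .
\end{equation}
Every continuous $f_0\ge0$ that is not identically zero has such a $\delta_0$.

\begin{thm}[Regularity conditional to the mass density]\label{t:main}
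Let $\gamma+2s\in(0,2]$ and $T<\infty$. Let $f$ be a solution of \eqref{e:boltzmann}, in the sense of Definition~\ref{d:solution}, that satisfies Assumption~\ref{a:mass} and \eqref{e:core}. Then for every derivative $D^k$ in $(t,x,v)$ and all $q,\tau>0$,
\begin{equation}\label{e:main}
\|\jb v^qD^kf\|_{L^\infty([\tau,T)\times\T^d\times\R^d)}\le C_{k,q,\tau}.
\end{equation}
The constant depends only on $k$, $q$, $\tau$, $T$, $d$, $B$, $M_0$, $\delta_0$ and the numbers $N_r$.
\end{thm}

The estimates of \cite{IS} do not depend on $T$. We recover this feature with two of the four conditions in \eqref{e:four}.

\begin{thm}[Estimates uniform in time]\label{t:uniform}
Let $\gamma+2s\in(0,2]$ and $T\le\infty$. Let $f$ be a solution of \eqref{e:boltzmann} that satisfies \eqref{e:core}, $M\le M_0$ and $E\le E_0$. Then \eqref{e:four} holds for $t\ge\tau$, and so does \eqref{e:main}. The constants depend on $E_0$ and on the quantities listed in Theorem~\ref{t:main}, except $T$.
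\end{thm}

\begin{remark}
Any other period can be treated by scaling. Unlike in \cite{IS}, the constants depend on the period, and they depend on $f_0$ also when $\gamma>0$.
\end{remark}

\subsection{Consequences of the main theorems}

\subsubsection{Convergence to equilibrium}
In \cite{IS}, it is deduced from \cite{DV,IMS2} that global solutions satisfying \eqref{e:four} converge to equilibrium. Theorem~\ref{t:uniform} therefore gives the following.

\begin{cor}
Let $\gamma+2s\in(0,2]$. A global solution with bounded mass and energy densities converges to a Maxwellian faster than any power of $t$.
\end{cor}

\subsubsection{Continuation criteria}
By \eqref{e:main}, the solution has a smooth and rapidly decaying limit as $t\to T$.

\begin{cor}
Assume \eqref{e:range} and $\gamma+2s\le2$. If a solution on $[0,T)$, with $T<\infty$, has no smooth and rapidly decaying extension to $[0,T]$, then $\limsup_{t\to T}\max_xM(t,x)=+\infty$.
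\end{cor}

The solution can then be restarted at time $T$ whenever a local existence theorem applies, such as \cite{HST3} for $d=3$ and $\gamma<0$.

\subsection{Open problems}
The best statement one could hope for is that $M\le M_0$ alone gives estimates uniform in time for every kernel. We fall short of it in three ways.
\begin{enumerate}
\item Under Assumption~\ref{a:mass} alone, our constants depend on $T$.
\item For hard potentials outside \eqref{e:range}, we need the moment of order $\gamma$. We have no reason to think that \eqref{e:range} is sharp.
\item We do not treat $\gamma+2s\le0$. This includes the endpoint $\gamma+2s=0$ of \cite{IS}, where the mass bound is critical for the $L^\infty$ estimate.
\end{enumerate}

\subsection{Previous results}
The closest results are \cite{IS} and \cite{HST1}, described above. For soft potentials, \cite{HST2} propagates decay under a moment of order lower than two together with an $L^p_v$ bound. It also gives continuation criteria for $\gamma+2s<0$. For the Landau equation with very soft potentials, Snelson and Solomon \cite{SS} replace the energy by a small moment and an $L^p_v$ bound. Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW} replace the entropy in \eqref{e:four} by bounds on the pressure and on higher moments, for hard potentials.

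Golding, Henderson and Silvestre \cite{GHS} obtain a criterion in terms of $\int_0^T\sup_{x,v}\jb v^{d+\gamma}f\dd t$. This quantity is not hydrodynamic, and their hypothesis is not comparable to ours. For the cut-off equation, \cite{HJKLP} derives lower bounds uniform in time, by compactness, from weighted bounds in $L^1_vL^\infty_x$. Implosions for the Landau equation with very hard potentials are constructed in \cite{BCGJVY}. The mass density of those solutions is unbounded.

\subsection{Strategy of proof}
We show that \eqref{e:four} holds for positive times and then apply \cite{IS}. The difficulty is that the diffusion in $v$ has no pointwise bound from above, since the energy density is not controlled, and none from below, since there may be vacuum. The proof has the following ingredients.
\begin{itemize}
\item A De Giorgi lemma that needs no lower bound on the mass (Section~\ref{s:degiorgi}). This is the main new tool. The source terms and the dissipation are both integrals over the collision partner $w$, and we compare them for each $w$ separately. The use of averaging lemmas in such iterations goes back to \cite{GIMV}; see \cite{AMSY} for the Boltzmann equation. The link between collisions and the Radon transform comes from \cite{Lions,Wennberg}.
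\item Lower bounds that depend on moments integrated in $x$ (Section~\ref{s:lower}). We follow the spreading scheme of \cite{IMS2,HST1}, with the De Giorgi lemma in place of the maximum principle.
\item Decay estimates (Section~\ref{s:decay}). They start from a barrier computation in the spirit of \cite{IMS1,GHS}. For hard potentials, we use that the \emph{total} energy is conserved. Particles of speed $R$ can then be dense only in a volume of order $R^{-2}$, and most of them leave it before colliding with each other.
\item A compactness argument of the type used in \cite{Des,Lions,AV}, for Theorem~\ref{t:uniform}. It shows that the lower bounds are renewed whenever little entropy is produced.
\end{itemize}

\subsection{Notation}
We write $\jb v=(1+|v|^2)^{1/2}$ and $\Tr=\partial_t+v\cdot\nabla_x$. The constants in $\lesssim$ may depend on $d$, $B$ and $M_0$, and further dependence is indicated. The letter $w$ denotes a collision partner of $v$, and $u=v-w$. Integrals without a differential are taken over all the variables $(t,x,v)$. We always assume $\gamma+2s\in(0,2]$, so that $|\gamma|<2$.

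\section{Preliminary estimates for the Boltzmann equation}

\begin{defn}\label{d:solution}
A \emph{solution} is a smooth function $f\ge0$ that solves \eqref{e:boltzmann} and for which every $\jb v^qD^kf$ is bounded on $[0,T']\times\T^d\times\R^d$, for each $T'<T$.
\end{defn}

These bounds are only used qualitatively. We rely on the following form of the main theorem of \cite{IS}.

\begin{thm}[\cite{IS}]\label{t:IS}
Let $\gamma+2s\in[0,2]$, and let $f$ be a solution on $[t_0,T)$ that satisfies \eqref{e:four}. Then every $\jb v^qD^kf$ is bounded for $t\ge t_0+\tau$. The bound depends only on $k,q,\tau,d,B$, the constants in \eqref{e:four} and, if $\gamma\le0$, the numbers $\sup\jb v^rf(t_0)$.
\end{thm}

\subsection{The collision operator}
Symmetrizing $b$ does not change $\Q(f,f)$, so we assume that $b$ is supported in $\theta\le\pi/2$. By the cancellation lemma and Carleman's representation \cite{ADVW,Sil},
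\begin{equation}\label{e:split}
\Q(f,g)=\LL_fg+c_b\nu g,\qquad\nu=f*|\cdot|^\gamma,\quad c_b>0,
\end{equation}
where
\begin{gather}
\LL_fg(v)=\PV\int(g(v')-g(v))K_f(v,v')\dd v'=\int f(w)\LL_wg(v)\dd w,\notag\\
K_f(v,v+p)\approx|p|^{-d-2s}\int_{u\perp p,\ |u|\ge|p|}f(v+u)|u|^{\gamma+2s+1}\dd u,\label{e:K}\\
\LL_wg(v)=\PV\int_{p\perp u,\ |p|\le|u|}(g(v+p)-g(v))\kk(u,p)\dd p,\qquad\kk(u,p)\approx|u|^{\gamma+2s}|p|^{1-d-2s}.\notag
\end{gather}
The kernel $\kk$ is even in $p$. Hence $|\LL_w\varphi|\lesssim|u|^{\gamma+2s}\|\varphi\|_{C^2}$. We also use the weak form
\begin{equation}\label{e:weak}
\int\Q(f,g)\varphi\dd v=\iiint f(v_*)g(v)\big(\varphi(v')-\varphi(v)\big)B\dd\sigma\dd v_*\dd v,
\end{equation}
which shows that $\int\Q(f,g)\dd v=0$. Let $\|\varphi\|_{H_r^\beta}=\|(1-r^2\Delta_v)^{\beta/2}\varphi\|_{L^2}$.

\begin{lemma}\label{l:negative}
Let $\beta\in(2s,2]$ and $0<r\le V$. If $g$ is supported in $B_V(w)$, then
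\[
\|\Q(\delta_w,g)\|_{H_r^{-\beta}}\lesssim_\beta(V/r)^{2s}\,\big\||u|^\gamma\min(1,|u|/r)^{\beta/2}g\big\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Take $w=0$. Let $J_\theta\varphi(v)$ be the mean of $\varphi(v')$ over the $\sigma$ with deviation angle $\theta$. Then $|v'-v|=|v|\sin(\theta/2)$, and the mean of $v'-v$ is $-v\sin^2(\theta/2)$. For $t\in[0,1]$, the point $v+t(v'-v)$ is obtained from $v$ by a rotation and a dilation. The angle and the ratio depend only on $(t,\theta)$, and the ratio lies in $[2^{-1/2},1]$. So the mean of $F(v+t(v'-v))$ defines an operator on $F$ that is bounded in $L^2$.

Put $\omega=|v|/r+|v|^2/r^2$. It follows, using Taylor's formula for the second bound, that
\[
\|(J_\theta-1)\varphi\|_{L^2}\lesssim\|\varphi\|_{L^2},\qquad\|\min(1,\theta^2\omega)^{-1}(J_\theta-1)\varphi\|_{L^2}\lesssim\|\varphi\|_{H^2_r}.
\]
By interpolation, $\|\min(1,\theta^2\omega)^{-\beta/2}(J_\theta-1)\varphi\|_{L^2}\lesssim\|\varphi\|_{H^\beta_r}$. In $B_V$ we have $\min(1,\theta^2\omega)\lesssim\min(1,|v|/r)\min(1,\theta V/r)^2$. We conclude by \eqref{e:weak}, since $\int_0^{\pi/2}\theta^{-1-2s}\min(1,\theta V/r)^\beta\dd\theta\lesssim(V/r)^{2s}$.
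\end{proof}

The next lemma is a version of the cone of nondegeneracy of \cite{Sil}.

\begin{lemma}\label{l:loss}
Let $f\ge\lambda$ in $B_1$, $R=\jb v$ and $|F\cap B_{1/4}(v)|\le m$. Let $\rho=C(Rm)^{1/d}$ with $C=C(d)$ large. If $\rho\le1/4$, then $\int_{B_\rho(v)\setminus F}K_f(v,v')\dd v'\gtrsim\lambda R^{\gamma+2s}\rho^{-2s}$.
\end{lemma}

\begin{proof}
If $|p\cdot v|\le|p|/2$, the hyperplane $v+p^\perp$ meets $B_1$ in a disc of radius at least $\sqrt3/2$. For such $p$ with $|p|\le1/4$, \eqref{e:K} gives $K_f(v,v+p)\gtrsim\lambda R^{\gamma+2s+1}|p|^{-d-2s}$. These $p$ fill a part of $B_\rho$ of measure $\gtrsim\rho^d/R$, which is at least $2m$ if $C$ is large.
\end{proof}

\subsection{A barrier}
The point of the next lemma is that slow partners do not appear on the right hand side.

\begin{lemma}\label{l:barrier}
Let $0\le f\le N\jb v^{-q}$ and $R=\jb{v_0}$. Let $\psi=N\jb v^{-q}\Phi$, where $\frac12\le\Phi\le2$ and $R|\nabla\Phi|+R^2|D^2\Phi|\le C_0$. Suppose that $q$ is large, depending on $d$, $B$ and $C_0$. At any $v\in B_{R/4}(v_0)$ where $f>\psi$, or where $\psi$ touches $f$ from above,
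\[
\LL_f(\min(f,\psi))+c_b\nu f\le C_q\psi\Lambda-\int_{B_{1/4}(v)}(\psi-f)_+(v')K_f(v,v')\dd v',
\]
where
\begin{equation}\label{e:Lambda}
\Lambda(v)=\int_{\jb w>R/q}f(w)|u|^\gamma(1+|u|/R)^{2s}\dd w .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C=\{\jb w\le R/q\}$ and $m_{\mathcal C}=\int_{\mathcal C}f$. It is enough to bound by $C_q\psi\Lambda$ the sum
\[
\PV\int_{\R^d\setminus\mathcal C}(\psi(v')-\psi(v))K_f\dd v'+\int_{\mathcal C}f(v')K_f\dd v'+c_b\nu f=:I_1+I_2+I_3 .
\]
Note that $3R/4\le\jb v\le5R/4$. If $\mathcal C$ is not empty, then $R\ge q\ge16$, and $R/2\le|v-w|\le2R$ for $w\in\mathcal C$. Below, $C$ and $c$ do not depend on $q$. We have $I_3\le C\psi(R^\gamma m_{\mathcal C}+\Lambda)$.

For $I_2$, let $v'\in\mathcal C$ and let $u$ be as in \eqref{e:K} with $p=v'-v$. Then $u\cdot v=u\cdot v'$ and $|v'|\le|u|/4$, so that $\jb{v+u}^2\ge\jb v^2+|u|^2/2$. Inserting the bound on $f$ in \eqref{e:K} gives $K_f(v,v')\le CR^\gamma\psi(v)$. Thus $I_2\le CR^\gamma m_{\mathcal C}\psi$.

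We split $I_1$ according to the partner $w$. Outside $\mathcal C$ we have $\psi\lesssim_q\psi(v)$, and in $B_{R/8}(v)$ we have $|D^2\psi|\lesssim_qR^{-2}\psi(v)$. So the partners $w\notin\mathcal C$ contribute at most $C_q\psi\Lambda$.

Let $w\in\mathcal C$ and $p\perp u$. Then $\jb{v+p}^2=\jb v^2+|p|^2+2p\cdot w$. In particular $v+p\notin\mathcal C$, and
\[
\jb{v+p}^{-q}=\jb v^{-q}G(p)(1+\zeta)^{-q/2},\qquad G(p)=\Big(1+\frac{|p|^2}{\jb v^2}\Big)^{-q/2},\quad\zeta=\frac{2p\cdot w}{\jb v^2+|p|^2}.
\]
Since $q|\zeta|\le4|p|/R\le8$, the product $(1+\zeta)^{-q/2}\Phi(v+p)$ equals $\Phi(v)$, plus an odd function of $p$, plus an error of at most $C|p|^2/R^2$. Moreover, $G\le1$ everywhere and $1-G\ge c$ for $|p|\ge R/\sqrt q$. Therefore
\[
\LL_w\psi(v)\le\psi(v)\Big(CR^\gamma-\int(1-G)\kk\dd p\Big)\le(C-cq^s)R^\gamma\psi(v).
\]
The terms containing $m_{\mathcal C}$ add up to at most $(C-cq^s)R^\gamma m_{\mathcal C}\psi$, which is nonpositive for large $q$.
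\end{proof}

\subsection{Moments}
The classical argument of Povzner (see \cite{Vil}) propagates moments integrated in $x$.

\begin{lemma}\label{l:moments}
If $\int f\jb v^{\gamma_+}\dd v\lesssim1$ for all $(t,x)$, then $\iint f(t)\jb v^j\dd v\dd x\lesssim_je^{C_jt}N_{j+d+1}$ for every $j\ge4$.
\end{lemma}

\begin{proof}
Let $G(v,v_*)=\int(|v'|^j+|v_*'|^j-|v|^j-|v_*|^j)b\dd\sigma$. Then
\[
\frac{\mathrm d}{\mathrm dt}\iint f|v|^j\dd v\dd x=\frac12\iiint f(v)f(v_*)|v-v_*|^\gamma G\dd v\dd v_*\dd x,
\]
and $|G|\lesssim|v-v_*|^2(|v|+|v_*|)^{j-2}$ by Taylor's formula. If $\gamma\le0$, this gives $|v-v_*|^\gamma G\lesssim\jb v^j+\jb{v_*}^j$.

If $\gamma>0$, we use that $G$ is symmetric, continuous and homogeneous, and that $G(v,0)<0$ for $v\neq0$. So $G\le0$ unless $|v|\approx|v_*|$, and $|v-v_*|^\gamma G\lesssim|v|^j|v_*|^\gamma$. In both cases Gronwall's lemma applies.
\end{proof}

\section{A De Giorgi lemma in the presence of vacuum}\label{s:degiorgi}

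In this section, $f$ is a solution with $M\le M_0$ and $I=[t_0,t_1]$ has length at most one.

\subsection{Subsolutions}

\begin{defn}
Let $z\le1$ be a smooth bounded function on $I\times\T^d\times\R^d$, with $z\le0$ at $t=t_0$ and for large $|v|$. We write $h=z_+$ and $g=h^2$. We call $z$ a \emph{subsolution with source} $S\ge0$ if $\Tr z-\LL_fh\le S$ wherever $z>0$.
\end{defn}

Let $\Gamma(h)=\int(h(v')-h(v))^2K_f\dd v'$. Then $\LL_fg=2h\LL_fh+\Gamma(h)$, and \eqref{e:split} gives
\begin{equation}\label{e:sub}
\Tr g+\Gamma(h)+c_b\nu g\le\Q(f,g)+2S .
\end{equation}
Define $\En_w(h)=\iint(h(v+p)-h(v))^2\kk(v-w,p)\dd p\dd v$. Integrating \eqref{e:sub}, we get
\begin{equation}\label{e:energy}
\sup_{t\in I}\iint g\dd v\dd x+\iiint f(w)\Big(\En_w(h)+\int|u|^\gamma g\dd v\Big)\dd w\dd x\dd t\lesssim\int S .
\end{equation}
In particular, $z\le0$ if $S=0$.

\subsection{Coercivity for a single partner}
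The operator $\LL_w$ only jumps along hyperplanes. It is still coercive on small sets, because the hyperplane turns with $v$.

\begin{lemma}\label{l:nash}
Let $0\le h\le1$, $g=h^2$, and $\eps,\eta\in(0,1]$. If $\int_{B_{3r}(w)}g\le\eps r^d$, then
\[
r^\gamma\big|\{h\ge\eta\}\cap\{r\le|u|\le2r\}\big|\lesssim\eta^{-4}\eps^{s/(2d)}\Big(\En_w(h)+\int|u|^\gamma g\dd v\Big).
\]
\end{lemma}

\begin{proof}
By scaling, we take $w=0$ and $r=1$. Let $\mathcal A=\{1\le|v|\le2\}$ and $\alpha=\frac12\eps^{1/(4d)}$. Let $Jh(v)$ be the mean of $h(v+p)$ over $p\perp v$ with $\alpha\le|p|\le2\alpha$. Then $\|h-Jh\|_{L^2(\mathcal A)}^2\lesssim\alpha^{2s}\En_0(h)$.

Let $\tilde g=g\one_{\{1\le|v|\le3\}}$, and let $\mathcal R\tilde g(e,\varrho)$ be its integral over the hyperplane $\{y\cdot e=\varrho\}$. On $\mathcal A$ we have $Jg(v)\lesssim\alpha^{1-d}\mathcal R\tilde g(v/|v|,|v|)$. The Plancherel formula for the Radon transform and the bound $\tilde g\le1$ give
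\[
\int_{S^{d-1}}\int_\R|\mathcal R\tilde g|^2\dd\varrho\dd e=c_d\iint\frac{\tilde g(v_1)\tilde g(v_2)}{|v_1-v_2|}\dd v_1\dd v_2\lesssim\eps^{1-1/d}\int\tilde g\dd v .
\]
Hence $\|Jg\|_{L^2(\mathcal A)}^2\lesssim\eps^{1/4}\int\tilde g\dd v$. Where $h\ge\eta$, either $|h-Jh|\ge\eta/2$ or $Jg\ge(Jh)^2\ge\eta^2/4$. We conclude by Chebyshev's inequality.
\end{proof}

\subsection{An averaging lemma}
We now measure the set where Lemma~\ref{l:nash} does not apply. Let $w_i$ run over the lattice $(r/\sqrt d)\mathbb Z^d$, and put
\[
Z_r=r^d\sum_i\Big|\Big\{(t,x)\in I\times\T^d:\int_{B_{4r}(w_i)}g\dd v>\eps r^d\Big\}\Big| .
\]

\begin{lemma}\label{l:averaging}
Let $z$ be a subsolution with source $S$, and let $U\ge\int S$ and $m\ge\sup_t\iint g\dd v\dd x$. Let $\eps,\mu\in(0,1]$ and $\beta\in(0,2]$. Assume that $m\le c_0\eps r^d$, with $c_0=c_0(d)$ small. Then
\[
\eps^2Z_r\lesssim(\mu+\Theta)U+\Theta^2\mu^{-1-2\beta}\|\Q(f,g)+2S\|_{L^2_{t,x}H_r^{-\beta}}^2,\qquad\Theta=(m/\eps)^{1/d}r^{-2}.
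\]
\end{lemma}

\begin{proof}
Let $F=\Q(f,g)+2S$. Cut $I$ into at most $1+2U/m$ intervals $I_j$, with left endpoints $\tau_j$, on each of which $2\int S\le m$. By \eqref{e:energy}, $\|g(\tau_j)\|_{L^2}^2\lesssim\min(m,U)$. Thus
\begin{equation}\label{e:data}
\|g\|_{L^2_{t,x,v}}^2+\sum_j\|g(\tau_j)\|_{L^2_{x,v}}^2\lesssim U .
\end{equation}
On $I_j$, let $W$ solve
\[
(\Tr+\mu r|D_x|)W=\mu r|D_x|g+F,\qquad W(\tau_j)=g(\tau_j).
\]
The Poisson semigroup preserves positivity, so $W\ge g$ by \eqref{e:sub}. Integrating the equation gives $\iint W\dd v\dd x\le2m$.

Let $0\le\varphi_i\le1$ be smooth cut-offs at scale $r$, equal to one in $B_{4r}(w_i)$ and supported in $B_{5r}(w_i)$. Put $\rho_i=\int W\varphi_i\dd v$. The Fourier coefficients of $\rho_i$ in $x$ are bounded by $2m$. Let $\xi_0=c(\eps r^d/m)^{1/d}$ with $c=c(d)$ small; then $\xi_0\ge1$ if $c_0$ is small. The frequencies $|\xi|<\xi_0$ contribute at most $\eps r^d/2$ to $\rho_i$. Calling $\rho_i^>$ the remaining part, we obtain
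\[
\eps^2Z_r\le4r^{-d}\sum_i\|\rho_i^>\|_{L^2_{t,x}}^2 .
\]

Fix $|\xi|\ge\xi_0$, so that $(r|\xi|)^{-1}\lesssim\Theta$, and let $\lambda=\mu r|\xi|$. Duhamel's formula splits $\hat\rho_i(t,\xi)$ into three terms. For the term coming from $g(\tau_j)$, we use Plancherel's theorem in the component of $v$ along $\xi$. Its squared $L^2_t$ norm, summed over $i$, is $\lesssim r^{d-1}|\xi|^{-1}\|\hat g(\tau_j,\xi)\|_{L^2_v}^2$.

For the two source terms, we extend the sources by zero outside $I_j$ and take the Fourier transform in time, with dual variable $\zeta$. The sources are then integrated in $v$ against
\[
\mathsf m_i=\frac{\varphi_i}{\lambda+\mathrm i(\zeta+\xi\cdot v)},\qquad\text{where}\quad\|\mathsf m_i\|_{H_r^n}^2\lesssim\mu^{-2n}\frac{r^{d-1}}{\lambda|\xi|}\quad\text{for }n=0,2 .
\]
The supports of the $\mathsf m_i$ have bounded overlap. By interpolation and duality, for any $G$ and $n\in[0,2]$,
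\[
\sum_i\Big|\int G\,\mathsf m_i\dd v\Big|^2\lesssim r^d\mu^{-1-2n}(r|\xi|)^{-2}\|G\|_{H_r^{-n}}^2 .
\]
We apply this to $G=\lambda\hat g$ with $n=0$, and to $G=\hat F$ with $n=\beta$. Summing over $\zeta$, $\xi$ and $j$, and using \eqref{e:data}, gives the result.
\end{proof}

\begin{cor}\label{c:step}
Let $z$ be a subsolution with $\int S\le U$. Let $\mathcal W\subset\R^d$ be such that $\int_{\mathcal W\cap B_r(w)}f\dd v\le a$ for all $t$, $x$ and $w$. Then
\[
\iint\!\!\int_{\mathcal W}f(w)\,r^\gamma\big|\{v:h\ge\eta,\ r\le|u|\le2r\}\big|\dd w\dd x\dd t\lesssim\eta^{-4}\eps^{s/(2d)}U+ar^\gamma Z_r .
\]
\end{cor}

\begin{proof}
Each $w$ lies in some $B_r(w_i)$, and then $B_{3r}(w)\subset B_{4r}(w_i)$. If the integral of $g$ over this last ball is at most $\eps r^d$, we use Lemma~\ref{l:nash} and \eqref{e:energy}. Otherwise we bound the measure by $Cr^d$.
\end{proof}

\subsection{The iteration}

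\begin{prop}[De Giorgi lemma]\label{p:degiorgi}
There are $P=P(d,\gamma,s)$ and $L_0=L_0(d,B,M_0)$ with the following property. Let $L\ge L_0$, and let $(z_\kappa)_{\kappa\in[0,1]}$ be a nonincreasing family of subsolutions with sources $S_\kappa$. Suppose that
\[
z_0\le0\ \text{ for }|v|\ge L,\qquad|\{z_0>0\}|\le L^{-P},\qquad z_\kappa\ge(\kappa'-\kappa)/L\ \text{ on }\{z_{\kappa'}>0\}\ \text{ for }\kappa<\kappa' .
\]
Assume also one of the following.
\begin{enumerate}
\item[(i)] $S_\kappa=L^3\one_{\{z_\kappa>0\}}\int_{|u|\ge1/L}f(w)\jb w^2\dd w$, and $\int f\jb v^4\one_{\{|v|>\ell\}}\le\ell^{-P}$ for all $\ell\ge L$.
\item[(ii)] $S_\kappa=L\one_{\{z_\kappa>0\}}$, and $\int f\jb v^2\dd v\le L$ for all $(t,x)$. Moreover, whenever $z_{\kappa'}(t,x,\cdot)$ takes a positive value and $\kappa<\kappa'$, we have $z_\kappa(t,x,\cdot)\ge(\kappa'-\kappa)/L-Lf(t,x,\cdot)$ in $B_1$.
\end{enumerate}
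Then $z_1\le0$.
\end{prop}

\begin{proof}
Let $\kappa_n=1-2^{-n}$ and $U_n=\int S_{\kappa_n}$. We prove by induction that $U_n\le(2^nL)^{-P/2}$. By \eqref{e:energy}, this gives the conclusion. The case $n=0$ follows from the hypotheses if $P$ is large.

Assume the bound for $n$. Write $\ell=2^nL$, $U=\ell^{-P/2}$ and $\eta=1/(2\ell)$, and let $h$, $g$, $S$ correspond to $\kappa_n$. Then $\{z_{\kappa_{n+1}}>0\}\subset\{h\ge\eta\}$. Below, $C$ and the implicit constants do not depend on $P$, $L$ or $n$.

We claim that for $1/\ell\le r\le4\ell$,
\begin{equation}\label{e:rhs}
\|\Q(f,g)+2S\|_{L^2_{t,x}H_r^{-2}}^2\lesssim\ell^CU .
\end{equation}
For the partners $|w|\le2\ell$, we use Lemma~\ref{l:negative} and the Cauchy--Schwarz inequality in $w$. Since $|u|^\gamma\min(1,|u|/r)^2\lesssim\ell^C$, their contribution to $\Q(f,g)$ has squared norm $\lesssim\ell^C\int\nu g\lesssim\ell^CU$. The partners $|w|>2\ell$ contribute, at each $(t,x)$, a norm
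\[
\lesssim\ell^C\|g\|_{L^2_v}\int_{|w|>2\ell}f\jb w^2\dd w .
\]
In case (i), the integral in $(t,x)$ of its square is $\lesssim\ell^C\int f\jb v^4\one_{\{|v|>\ell\}}\le\ell^{C-P}$. In case (ii), it is $\lesssim\ell^C\int g\lesssim\ell^CU$. Finally $\|S\|_{L^2}^2\lesssim\ell^CU$, by the same splitting in case (i) and trivially in case (ii). This proves \eqref{e:rhs}.

We apply Lemma~\ref{l:averaging} with $\beta=2$, $m=CU$, $\mu=U^{1/(5d)}$ and $\eps=U^{1/(20d)}$. The condition $m\le c_0\eps r^d$ holds when $P$ and $L_0$ are large. We get $Z_r\lesssim\ell^CU^{1+1/(20d)}$. Summing Corollary~\ref{c:step} over dyadic $r\in[1/\ell,4\ell]$ gives, with $c=s/(40d^2)$,
\[
Y:=\iint\!\!\int_{|w|\le2\ell}f(w)\big|\{v:h\ge\eta,\ |u|\ge1/L\}\big|\dd w\dd x\dd t\lesssim\ell^CU^{1+c}.
\]
In case (i), $U_{n+1}\lesssim\ell^C(Y+\ell^{-P})$.

In case (ii), consider a point $(t,x)$ where $z_{\kappa_{n+1}}$ takes a positive value, so that $h\ge\eta-Lf$ in $B_1$. If $f\ge\eta/(2L)$ on half of $B_1$, then $\int_{|w|\le1,\,|u|\ge1/L}f\dd w\gtrsim\ell^{-2}$ for every $v$. Otherwise $\int_{B_1}g\dd v\gtrsim\eta^2$, and this exceeds $\eps$. Hence $U_{n+1}\lesssim\ell^C(Y+Z_1)$.

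In both cases $U_{n+1}\lesssim\ell^{C-cP/2}\ell^{-P/2}$. We fix $P$ with $cP/2\ge C+1$. For $L_0$ large, we obtain $U_{n+1}\le(2\ell)^{-P/2}$.
\end{proof}

\section{Lower bounds}\label{s:lower}

In this section we assume $M\le M_0$, and that for some $X$
\begin{equation}\label{e:X}
\text{either}\quad\sup_t\iint f\jb v^{P+5}\dd v\dd x\le X\qquad\text{or}\qquad\sup_{t,x}\int f\jb v^2\dd v\le X .
\end{equation}
Constants may depend on $X$. If $\psi$ is smooth, $a>0$ and $z=(\psi-f)/a$, the equation gives
\begin{equation}\label{e:lowerid}
a(\Tr z-\LL_fh)\le\Tr\psi-\LL_f\psi-\int(f-\psi)_+(v')K_f\dd v'\qquad\text{where }z>0 .
\end{equation}

\begin{lemma}[Comparison]\label{l:comparison}
For each $V\ge1$ there is $\tau_1>0$ with the following property. Let $|I|\le\tau_1$ and $a>0$. Let $\psi=a\varphi$, where $0\le\varphi\le1$ is smooth, supported in $\{|v|\le V\}$, and $|D_v^2\varphi|\le V$. Suppose that $f\ge\psi$ at $t=t_0$, and that $\Tr\psi\le\int(f-\psi)_+(v')K_f\dd v'$ wherever $f<\psi$. Then $f\ge\psi-a/10$ for $t\in I$.
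\end{lemma}

\begin{proof}
Let $z_\kappa=\varphi-f/a-(1+\kappa)/40-(t-t_0)/(20\tau_1)$. By \eqref{e:lowerid}, where $z_\kappa>0$,
\[
\Tr z_\kappa-\LL_f(z_\kappa)_+\le C_V\int f(w)|u|^{\gamma+2s}\dd w-\frac1{20\tau_1}.
\]
Under the second condition in \eqref{e:X}, the right hand side is negative for small $\tau_1$, and we conclude by \eqref{e:energy}.

Under the first condition, the last term absorbs the partners with $|u|\le1$. Then (i) of Proposition~\ref{p:degiorgi} holds for some $L=L(V,X)$. Since $|\{z_0>0\}|\lesssim\tau_1V^d$, the proposition applies when $\tau_1$ is small.
\end{proof}

It is important that $\tau_1$ does not depend on $a$.

\begin{lemma}[Spreading]\label{l:spread}
For each $V\ge1$ there are $\tau_2,c>0$ with the following property. Let $\varrho\in[1/V,V]$, $|v_0|\le V$, $\tau\le\tau_2$ and $\lambda\in(0,1]$. If $f(t_0)\ge\lambda$ on $B_{10\varrho\tau}(x_0)\times B_\varrho(v_0)$, then $f(t_0+\tau,x_0+\tau v_0,\cdot)\ge c\tau\lambda^2$ on $B_{1.1\varrho}(v_0)$.
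\end{lemma}

\begin{proof}
Let $y=(x-x_0-(t-t_0)v)/(\varrho\tau)$ and $\bar v=(v-v_0)/\varrho$, so that $\Tr y=0$. Let $\chi_{\alpha,\alpha'}$ be a smooth cut-off equal to one in $B_\alpha$ and supported in $B_{\alpha'}$. The barriers below are periodized in $x$.

Lemma~\ref{l:comparison} with $\psi=\lambda\chi_{8,10}(y)\chi_{0.95,1}(\bar v)$ shows that $f\ge0.9\lambda$ where $|y|\le8$ and $|\bar v|\le0.95$.

Next, let $\psi=c\lambda^2(t-t_0)\chi_{4,5}(y)\chi_{1.1,1.2}(\bar v)$, so that $\psi\le\lambda/2$ and $\Tr\psi\le c\lambda^2$. For $(t,x,v)$ in its support, we have $f(t,x,\cdot)\ge0.9\lambda$ in $B_{0.95\varrho}(v_0)$. Choose orthogonal unit vectors $e_1,e_2$ with $\bar v=|\bar v|(e_1+e_2)/\sqrt2$. Then the partner $w=v-0.9\varrho e_1$ and the jump $p=-0.85\varrho e_2$ satisfy $p\perp u$ and $|p|<|u|$. Moreover, $w$ and $v+p$ lie in the closed ball $\overline B_{0.9\varrho}(v_0)$. Integrating over nearby pairs $(w,p)$ gives $\int(f-\psi)_+K_f\dd v'\gtrsim_V\lambda^2$. For small $c$, Lemma~\ref{l:comparison} applies with $a=c\lambda^2\tau$.
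\end{proof}

\begin{prop}\label{p:lower}
Assume \eqref{e:core} and \eqref{e:X}, and let $0<t_1<T<\infty$. Then $f\ge\lambda$ on $[t_1,T)\times\T^d\times B_1$, for some $\lambda>0$ that depends only on $t_1$, $T$, $\delta_0$, $X$, $M_0$, $d$ and $B$.
\end{prop}

\begin{proof}
One application of Lemma~\ref{l:spread} to a product of balls has three effects. It multiplies the radius $\varrho$ in $v$ by $1.1$, moves the center in $x$ by $\tau v_0$, and reduces the radius in $x$ by $10\varrho\tau$. Fix $(t,x)$ with $t\ge t_1$, and let $V=2\sqrt d/t_1$.

A bounded number of very short steps gives a lower bound on $B_{\delta_0/2}(x')\times B_{V+1}$ at some time $t'\le t_1/3$. Choose $|v_1|\le V$ with $x'+(t-t')v_1=x$ in $\T^d$. We continue with balls centered at $v_1$. We first keep the fixed radius $\varrho=\delta_0/(80(1+T))$ until shortly before time $t$. This costs at most $\delta_0/8$ of the radius in $x$. A bounded number of very short steps, ending at time $t$, then enlarges the ball of velocities to $B_{V+1}(v_1)\supset B_1$. The number of steps is bounded above, and their lengths are bounded below, uniformly in $(t,x)$.
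\end{proof}

\section{Decay estimates}\label{s:decay}

\begin{prop}\label{p:decay}
Under the hypotheses of Theorem~\ref{t:main}, for every large $q$, the function $N(t)=\sup_{x,v}\jb v^qf(t)$ is bounded on $[0,T)$. The bound depends only on $q$, $T$, $d$, $B$, $M_0$, $\delta_0$ and the numbers $N_r$.
\end{prop}

In the proof, constants may depend on all of these quantities, but exponents of $R$ and $R_*$ do not depend on $q$ unless $q$ appears in them. Lemma~\ref{l:moments} applies except when $\gamma>0$ and only the mass density is bounded. That case is treated in Step 5.

\begin{proof}
\textsc{Step 1: reduction.}
Suppose first that $\gamma<0$. At a point where $N(t)$ is attained, Lemma~\ref{l:barrier} applies with $\Phi=1$, and $\Lambda\lesssim N(t)$. Hence $N'\lesssim N^2$, and $N(t)\le2N(0)$ up to some time $t_\flat\gtrsim1/N(0)$. By Lemma~\ref{l:moments} and Proposition~\ref{p:lower},
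\begin{equation}\label{e:lam}
f\ge\lambda>0\quad\text{on }[t_\flat,T)\times\T^d\times B_1\qquad(\gamma<0).
\end{equation}

For any $\gamma$, it is enough to find $\tau_0\in(0,1]$ and $N_*\ge4N(0)$ such that the following cannot happen on an interval $I=[t_0,t_1]$ of length at most $\tau_0$:
\[
N(t_0)=N/2,\qquad N(t)\le N\ \text{ on }I,\qquad N(t_1)=N\ge N_* .
\]
Indeed, we then get $N(t)\le2^{1+T/\tau_0}N_*$. Suppose that it does happen, and let $N(t_1)$ be attained at $(\bar x,\bar v)$. Put
\[
R=\jb{\bar v},\qquad R_*=N^{1/q},\qquad A=f(t_1,\bar x,\bar v)=(R_*/R)^q .
\]
We may assume that $R_*$ is as large as we wish, once $q$ and $\tau_0$ are fixed.

\medskip
\textsc{Step 2: a family of subsolutions.}
Let $0\le\chi\le1$ be a smooth function at scale $R$, with $\chi(\bar v)=0$ and $\chi=1$ outside $B_{R/4}(\bar v)$. For $\kappa\in[0,2]$, let
\[
\psi_\kappa=N\jb v^{-q}\Big(\frac12+\frac\kappa8+\frac{t-t_0}{8\tau_0}+\chi(v)\Big),\qquad z_\kappa=\frac{f-\psi_\kappa}{(4/3)^qA}.
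\]
Then $z_\kappa\le1$, and $z_\kappa\le0$ at $t_0$ and outside $B_{R/4}(\bar v)$. On $\{z_{\kappa'}>0\}$ we have $f\gtrsim A$, and $z_\kappa\gtrsim\kappa'-\kappa$ for $\kappa<\kappa'$. Since $z_2(t_1,\bar x,\bar v)>0$, proving $z_2\le0$ gives a contradiction.

We have $f-(f-\psi_\kappa)_+=\min(f,\psi_\kappa)$ and $\Tr\psi_\kappa\ge\psi_\kappa/(16\tau_0)$. By Lemma~\ref{l:barrier},
\begin{equation}\label{e:source}
\Tr z_\kappa-\LL_f(z_\kappa)_+\lesssim(\Lambda-c/\tau_0)_+\qquad\text{where }z_\kappa>0 .
\end{equation}
So any part of $\Lambda$ that is $\lesssim1$ can be discarded by taking $\tau_0$ small.

The bound $f\le N\jb v^{-q}$ gives $\Lambda\lesssim AR^{d+\gamma}$. If $AR^{d+\gamma}\le1$, the source vanishes and we are done. We thus assume $A>R^{-d-\gamma}$, which implies $R\le R_*^{3/2}$. Define
\[
r_0=A^{-1/(d+\gamma)}\ \text{ if }\gamma<0,\qquad r_0=\max\big(1,A^{-1/(d+\gamma)}\big)\ \text{ if }\gamma\ge0 .
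\]
Then $r_0\le R$. The partners in \eqref{e:Lambda} satisfy $f(w)\lesssim A$, and their total mass is at most $M_0$. So those with $|u|\le r_0$ contribute $\lesssim1$ to $\Lambda$, and we discard them.

Let $L\ge\max(R_*^2,1/r_0)$. For $|u|\ge1/L$ and $|v|\le L$, we have $|u|^\gamma(1+|u|)^{2s}\lesssim L^2\jb w^2$. For $\ell\ge L$, we have $\int_{|v|>\ell}f\jb v^4\dd v\lesssim\ell^{d+4-q/2}$. Hence, for large $q$ and $R_*$, Proposition~\ref{p:degiorgi}(i) applies to the family $(z_{1+\kappa})$ and gives $z_2\le0$, provided that
\begin{equation}\label{e:goal}
|\{z_1>0\}|\le L^{-P}.
\end{equation}

\medskip
\textsc{Step 3: large values of $A$.}
Fix $C_1>\max(2P+1,6d/(\gamma+2s))$, and suppose that $A\ge R_*^{C_1}$. In particular $R\le R_*$.

If $\gamma\ge0$, we take $L=R_*^2$. The mass bound gives $|\{z_1>0\}|\lesssim1/A$, and \eqref{e:goal} follows.

If $\gamma<0$, we argue at the point $(t_1,\bar x,\bar v)$, where $\Tr f\ge0$. Note that $t_1>t_\flat$. We have $\int f\jb w^2\dd w\lesssim R_*^4$, using the mass for $|w|\le R_*^2$ and the decay elsewhere. Thus $\Lambda\lesssim A^{-\gamma/d}+R_*^4$. The set $F=\{v:f>A/2\}$ has measure at most $2M_0/A$. We use \eqref{e:lam} and Lemma~\ref{l:loss}, with $\rho\approx(R/A)^{1/d}$. This radius is so small that $N\jb v^{-q}\ge3A/4$ in $B_\rho(\bar v)$. Lemma~\ref{l:barrier} with $\Phi=1$ now gives
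\[
0\le\Q(f,f)\le A\Big(CA^{-\gamma/d}+CR_*^4-c\lambda A^{2s/d}R_*^{-1}\Big).
\]
By the choice of $C_1$, the right hand side is negative for large $R_*$. This is a contradiction.

\medskip
\textsc{Step 4: moderate values of $A$.}
From now on $A<R_*^{C_1}$, so that $R>R_*^{1-C_1/q}\ge R_*^{1/2}$. We take $L=R_*^{C_2}$ with $C_2=\max(2,C_1/(d+\gamma))$. For \eqref{e:goal}, it suffices to prove that
\begin{equation}\label{e:goal2}
|\{z_1>0\}|\lesssim R^{-2C_2P-1}.
\end{equation}
When Lemma~\ref{l:moments} applies, we have $|\{z_1>0\}|\lesssim A^{-1}R^{-j}\le R^{d+2-j}$ for any fixed $j$. This proves \eqref{e:goal2}.

\medskip
\textsc{Step 5: hard potentials with only the mass bound.}
Here $0<\gamma\le1$ and $\gamma+4s<4/d$. Fix $\beta\in(2s,2]$ and $c_1>0$ such that
\begin{equation}\label{e:beta}
\gamma+2\beta+c_1(1+2\beta)-4/d\le-c_1 .
\end{equation}
Let $\delta>0$ be small, to be chosen in terms of $c_1$, $d$ and $s$, and let $V=R^{1+2\delta}$. For $q$ large we have $R_*\le R^{1+\delta}$ and
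\begin{equation}\label{e:far}
\int_{|w|>V}f\jb w^2\dd w\lesssim R^{(1+\delta)q}V^{d+2-q}\lesssim1 .
\end{equation}
So we discard these partners too. With $\mathcal W=\{\jb w>R/q,\ |w|\le V\}$, the function $z_\kappa$ has the source
\[
S_\kappa=C\one_{\{z_\kappa>0\}}\int_{\mathcal W\cap\{|u|\ge r_0\}}f(w)|u|^\gamma(1+|u|/R)^{2s}\dd w\lesssim R^{\gamma+C\delta}.
\]
Let $U_\kappa=\int S_\kappa$. We claim that for some $c>0$ and all $\kappa<\kappa'$,
\begin{equation}\label{e:gain}
U_{\kappa'}\lesssim(\kappa'-\kappa)^{-4}R^{-c}U_\kappa .
\end{equation}

Let $g=(z_\kappa)_+^2$ and $r\in[r_0,2V]$. Note that $r\ge1$ and $Ar^d\ge r^{-\gamma}$. The partners in $\mathcal W$ have mass $\lesssim a:=\min(1,Ar^d)$ in any ball of radius $r$. Since the total energy is conserved,
\[
\sup_t\iint g\dd v\dd x\le m:=\frac C{AR^2}.
\]
We take $\eps=R^{-c_1/4}$ and $\mu=R^{-c_1}r^{-\gamma}$. Then $m/r^d\lesssim R^{-2}V^\gamma$, which is much smaller than $\eps$. So Lemma~\ref{l:averaging} applies, with
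\[
\Theta\lesssim(\eps a)^{-1/d}R^{-2/d}r^{-1}.
\]
We use Lemma~\ref{l:negative} with the Cauchy--Schwarz inequality for $|w|\le V$, and with \eqref{e:far} for $|w|>V$. Together with \eqref{e:energy}, this gives
\[
\|\Q(f,g)+2S_\kappa\|_{L^2_{t,x}H_r^{-\beta}}^2\lesssim V^\gamma(V/r)^{4s}\int\nu g+\int g+R^{\gamma+C\delta}U_\kappa\lesssim R^{\gamma+C\delta}(R/r)^{2\beta}U_\kappa .
\]
Since $a\le1$ and $d\ge2$, we obtain
\[
ar^\gamma Z_r\lesssim\eps^{-3}R^{C\delta}\Big(R^{-c_1}+r^{\gamma-1}R^{-2/d}+r^{(\gamma-1)(2+2\beta)}R^{\gamma+2\beta+c_1(1+2\beta)-4/d}\Big)U_\kappa .
\]
By \eqref{e:beta} and $\gamma\le1$, this is $\lesssim R^{C\delta-c_1/4}U_\kappa$.

We now apply Corollary~\ref{c:step} with $\eta\approx\kappa'-\kappa$, and sum over the $O(\ln R)$ dyadic values of $r$ in $[r_0,2V]$. The factor $(1+|u|/R)^{2s}$ costs at most $R^{C\delta}$. We get
\[
U_{\kappa'}\lesssim(\kappa'-\kappa)^{-4}R^{C\delta}\big(R^{-c_1s/(8d)}+R^{-c_1/4}\big)U_\kappa .
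\]
This proves \eqref{e:gain} when $\delta$ is small.

Finally, $U_0\lesssim R^{d+2}$. We apply \eqref{e:gain} to the levels $\kappa=0,1/n,\dots,1-1/n$ and use \eqref{e:energy}:
\[
|\{z_1>0\}|\lesssim_nU_{1-1/n}\lesssim_nR^{d+2-c(n-1)}.
\]
For a fixed large $n$, this is \eqref{e:goal2}.
\end{proof}

\section{The proofs of Theorems~\ref{t:main} and \ref{t:uniform}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:decay} bounds $\jb v^qf$ on $[0,T)$ for every $q$. This bounds $E$ and $H$ from above, and it gives \eqref{e:X}. Proposition~\ref{p:lower} then bounds $M$ from below for $t\ge\tau/2$. We conclude by applying Theorem~\ref{t:IS} on $[\tau/2,T)$.
\end{proof}

We turn to Theorem~\ref{t:uniform}. Its hypotheses imply Assumption~\ref{a:mass}, after increasing $M_0$. The total mass is bounded below in terms of $\delta_0$, and the total entropy is bounded above in terms of $M_0$ and $N_0$. Let $D(t,x)=-\int\Q(f,f)\ln f\dd v$ be the entropy production. By the H-theorem, $\iint f|\ln f|\dd v\dd x\le D_0$ at all times and $\iint D\dd x\dd t\le D_0$, where $D_0$ does not depend on $T$.

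\begin{lemma}\label{l:equilibrium}
There is $k>0$ such that for every $\eps>0$ there is an integer $n$ with the following property. If $\int_{t_0}^{t_0+n}\!\int D\dd x\dd t\le1/n$, then
\[
\big|\{f<k\}\cap\big([t_0,t_0+1]\times\T^d\times B_2\big)\big|\le\eps .
\]
The numbers $k$ and $n$ depend on $f$ only through $M_0$, $E_0$, $D_0$ and the lower bound on the total mass.
\end{lemma}

\begin{proof}
The Maxwellians that obey these bounds form a compact family. We choose $k$ so that all of them are at least $2k$ in $B_2$. Let $f_n$ be solutions on $[0,n]$ with the same bounds, and with entropy production at most $1/n$. It is enough to show that a subsequence converges in $L^1_{\rm loc}$ to a Maxwellian that does not depend on $(t,x)$.

\emph{Compactness.} For $\delta>0$, let $\phi(f)=f/(1+\delta f)$. By concavity,
\[
\Tr\phi(f_n)=\Q(f_n,\phi(f_n))+c_b\nu_n\big(f_n\phi'(f_n)-\phi(f_n)\big)+\Gamma_n,\qquad\Gamma_n\ge0 .
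\]
The second term on the right is bounded in $L^1$ on bounded time intervals. Integrating the equation shows that $\Gamma_n$ is bounded there too. By \eqref{e:weak}, the first term is bounded in the dual of $C^2_v$, uniformly in $(t,x)$. By the averaging lemma with velocity derivatives of measures on the right hand side \cite{DLM}, the velocity averages of $\phi(f_n)$ are compact in $L^1_{\rm loc}$.

Let $\eta>0$. At the points $(t,x)$ where the mass is at least $\eta$ and $\int f_n|\ln f_n|\dd v\le1/\eta$, the estimate of \cite{ADVW} gives $\|\sqrt{f_n}\|_{H^s(B_R)}^2\le C_{\eta,R}(1+D_n)$. The other points carry a mass $O(\eta)$ per unit time. So $\phi(f_n)$ is close in $L^1_{\rm loc}$ to its mollifications in $v$, uniformly in $n$, and it is compact. By the bounds on entropy and energy, a subsequence of $f_n$ converges to some $f$, almost everywhere and in $L^1$ on bounded time intervals.

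\emph{The limit.} By Fatou's lemma, $f(v')f(v_*')=f(v)f(v_*)$ almost everywhere. Hence $f(t,x,\cdot)$ is a Maxwellian or zero for almost every $(t,x)$; see \cite{Vil}. For a test function $\varphi$, the Cauchy--Schwarz inequality gives
\[
\Big|\int\Q(f_n,f_n)\varphi\dd v\Big|^2\lesssim_\varphi D_n\iint f_n(v)f_n(v_*)|v-v_*|^{\gamma+2s}\dd v\dd v_* .
\]
So $\Tr f=0$, and $f(t,x,v)=F(x-tv,v)$ for all $t\ge0$, with $\jb v^2F\in L^1$.

Approximate $F$ by trigonometric polynomials in $x$ and use the Riemann--Lebesgue lemma. This shows that the mass, momentum and energy densities of $f(t)$ converge in $L^1(\T^d)$, as $t\to\infty$, to those of $\int F\dd x$. Let $\mathcal M$ be the Maxwellian with these moments. Along a sequence of times, $f(t)\to\mathcal M$ almost everywhere, and hence in $L^1$ because the masses agree. Since $\|f(t)-\mathcal M\|_{L^1}$ does not depend on $t$, we conclude that $f=\mathcal M$.
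\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniform}]
\textsc{Step 1: a uniform lower bound.}
Let $I=[t_0,t_0+1]$. Let $\chi(t)$ increase smoothly from $0$ to $1$ on $I$, and let $\varphi(v)$ be a cut-off equal to one in $B_1$ and supported in $B_2$. Put
\[
z_\kappa=\chi(t)\varphi(v)-f/k-(1+\kappa)/10 .
\]
By \eqref{e:lowerid} and the energy bound, $z_\kappa$ has the source $C\one_{\{z_\kappa>0\}}$. If $z_{\kappa'}(t,x,\cdot)$ takes a positive value, then $\chi(t)>(1+\kappa')/10$. In that case $z_\kappa\ge(\kappa'-\kappa)/10-f/k$ in $B_1$. So (ii) of Proposition~\ref{p:degiorgi} holds for some $L$ independent of $t_0$ and $T$.

Let $n$ be given by Lemma~\ref{l:equilibrium} with $\eps=L^{-P}$. Note that $\{z_0>0\}\subset\{f<k,\ |v|<2\}$. Whenever the entropy produced on $[t_0,t_0+n]$ is at most $1/n$, Proposition~\ref{p:degiorgi} gives
\[
f(t_0+1)\ge4k/5\quad\text{on }\T^d\times B_1 .
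\]
Every interval of length $T_1=n(\lceil nD_0\rceil+1)$ contains such an interval $[t_0,t_0+n]$. For $t\ge T_1+2$, we find one inside $[t-T_1-2,t-2]$ and apply Proposition~\ref{p:lower} from the time $t_0+1$. For $t<T_1+2$, we apply it from time zero. Thus $f\ge\lambda$ on $[\tau/2,T)\times\T^d\times B_1$, with $\lambda>0$ independent of $T$.

\medskip
\textsc{Step 2: a uniform upper bound.}
We may assume $\tau\le1$. Proposition~\ref{p:decay} bounds $\jb v^qf$ for $t\le1$ and every $q$. For later times we argue as in \cite{Sil}. Let $A=\|f(t)\|_{L^\infty}$ be large and attained at $(x,v)$, and let $R=\jb v$. The set $\{f>A/2\}\cap B_{1/4}(v)$ has measure $\lesssim1/(AR^2)$. By Lemma~\ref{l:loss},
\[
\Q(f,f)\le A\Big(CR^{\gamma_+}+CA^{\gamma_-/d}-c\lambda R^{\gamma+2s}A^{2s/d}\Big),\qquad\gamma_-=\max(-\gamma,0).
\]
Since $\gamma+2s>0$, this is negative once $A$ exceeds a constant. So $f$, and hence $H$, is bounded above independently of $T$.

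We have verified \eqref{e:four} on $[\tau/2,T)$, and Theorem~\ref{t:IS} gives \eqref{e:main}.
\end{proof}

\end{document}
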